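\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\bpsi}{\bar\psi}
\newcommand{\bphi}{\bar\phi}
\newcommand{\sq}{\square}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\epsilon}
\newcommand{\vep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
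\newcommand{\sZ}{\mathsf Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Mass generation in the continuum Gross-Neveu model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the massless Gross-Neveu model with $n$ flavors in two Euclidean dimensions. For every $n\ge2$ we show that the partition function and the correlation functions converge as the ultraviolet cutoff is removed, on tori of any size. We also prove upper and lower stability bounds with exponent linear in the volume. For large $n$ we then take the infinite volume limit. It is the average of two Euclidean invariant, reflection positive states. Each of them breaks the chiral symmetry and has a mass gap.
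\end{abstract}

\section{Introduction}

An asymptotically free field theory poses two different problems. Under renormalization group (RG) transformations its coupling constant evolves as
\be
g_{k+1}=g_k+\beta g_k^2+\cO(g_k^3),\qquad \beta>0 .
\ee
The ultraviolet problem is to tune the bare value so that a given small value $g_f$ is reached at unit length, and then to remove the cutoff. The infrared problem begins where this one ends, since the same equation then carries $g_k$ out of the perturbative region. One expects that a mass of order $e^{-\textrm{const}/g_f}$ appears although the action contains none.

The standard example is the Gross-Neveu model. It has $n\ge 2$ massless Dirac fields in two dimensions with interaction $g\int(\bpsi\psi)^2$, and a discrete chiral symmetry forbids a mass term. Dimock and Yuan \cite{DiYu24} controlled its RG flow down to unit length. They deduced that on the unit torus, for small $g_f$, the partition function stays between $\frac12$ and $\frac32$ uniformly in the cutoff. They left open the removal of the cutoff and the infinite volume limit.

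In this paper we remove the cutoff and extend the stability bound to every volume, for all $n\geq 2$ (theorem \ref{thm1}). For large $n$ we also solve the infrared problem (theorem \ref{thm2}). The infinite volume limit of the continuum theory exists, the chiral symmetry is broken, and in each of the two phases all truncated correlations decay exponentially.

The main step is a way to continue the flow through the strong coupling region. At unit length we add a repulsive interaction between block averages of the field, chosen to cancel $g_f$ to first order. We compensate for it exactly by a real Gaussian field $\si$ which is constant on blocks and acts as a mass. For fixed $\si$ the fermions now stay weakly coupled down to the scale of the generated mass, and we can compute the effective potential of $\si$ uniformly in the cutoff. It is a double well. Chessboard estimates and Laplace's method then give the partition function on tori of side $\cO(\log n)$ with a small relative error. A doubling argument for the transfer matrix turns this into a gap in all larger volumes. No cluster expansion in $\si$ is needed.

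We recall earlier work. The model is due to Mitter and Weisz \cite{MiWe73} and to Gross and Neveu \cite{GrNe74}, who found mass generation in the $1/n$ expansion. Gawedzki and Kupiainen \cite{GaKu85} and Feldman, Magnen, Rivasseau and S\'en\'eor \cite{FMRS86} solved the ultraviolet problem at weak coupling. Later constructions are in \cite{DR00} and \cite{Duc24}. In infinite volume these results use an explicit mass, which stops the flow while the coupling is small. For the massless model in a fixed volume, Dimock \cite{Dim25} bounded the correlation functions uniformly in the cutoff. On the infrared side, Kopper, Magnen and Rivasseau \cite{KMR95} proved mass generation for large $n$ with a fixed ultraviolet cutoff. Fabbri and Goller \cite{FaGo26} proved long range order for large $n$ at a fixed lattice spacing, using chessboard estimates for an auxiliary field. They note that symmetry breaking without the cutoff was open for every version of the model.

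Several of our tools are borrowed. The tree and determinant bounds come from \cite{GaKu85}, \cite{Les87}, \cite{AR98}, \cite{SW00}, and our norms resemble those of \cite{GMR21}. Chessboard estimates are from \cite{FrLi78}, \cite{FILS78}. The criterion for a gap by doubling a torus appears in \cite{OAI26} for a unique vacuum, and extensions, including one to nearly degenerate ground states, are given by Grover \cite{Gro26}. Lemma \ref{doubling} is a version for two vacua. We do not use the estimates of \cite{DiYu24}, since we need constants independent of $n$.

A mass gap is expected for every $n\ge2$, and we prove it only for large $n$. We do not study the particle spectrum or the scattering, and we do not check the growth condition in the Osterwalder-Schrader axioms.

\section{Preliminaries}

\subsection{Notation}

We write the $n$ Dirac fields in terms of $\nu=2n$ Majorana fields $\psi^i_\pm(x)$, $1\le i\le\nu$, as in \cite{DHN75}. The free covariance is diagonal in all indices, with entries
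\be
G_\pm(x)=\frac1{2\pi(x_0\pm ix_1)},\qquad \tilde G_\pm(p)=\frac1{ip_0\mp p_1},
\qquad\textrm{and}\qquad \bpsi\psi=i\sum_{j=1}^\nu\psi^j_+\psi^j_- .
\ee
To recover a Dirac field $\Psi$, take the first two Pauli matrices as gamma matrices and put
\[
(\Psi_1,\bar\Psi_2)=2^{-1/2}(\psi_+^{2j-1}\pm i\psi_+^{2j}),\qquad (\Psi_2,\bar\Psi_1)=\pm i\,2^{-1/2}(\psi_-^{2j-1}\pm i\psi_-^{2j}).
\]
The model is invariant under $O(\nu)$ and under the chiral transformation $\psi_-\to-\psi_-$. It is also invariant under complex conjugation combined with $\psi_+\leftrightarrow\psi_-$. This fixes $\bpsi\psi$, and it makes our coupling constants and partition functions real.

A \emph{torus} is $\bbT=\bbR^2/\Gamma$, where $\Gamma$ is generated by two orthogonal vectors in $\bbZ^2$. Its area is $|\bbT|$ and its shorter side is $\ell$. We write $\bbT_{a,b}$ for the torus with generators $(a,0),(0,b)$. Fields are antiperiodic along both generators. On square tori we also allow the \emph{periodic case} of \cite{DiYu24}, in which the fields are periodic and the mode $p=0$ is omitted. A covariance $C$ on the plane defines one on $\bbT$, denoted $C^\bbT$, by the Fourier series with coefficients $\tilde C(p)$.

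Let $L$ be a large power of two and $\ep=L^{-N}$. Fix a smooth radial $\rho\ge0$, supported in $|x|<\frac12$ and with integral one, and put $\rho_\ep(x)=\ep^{-2}\rho(x/\ep)$. We use two cutoffs.
\begin{itemize}
\item[(I)] $\psi_\ep$ is $\psi$ multiplied by $e^{-\ep^2p^2/2}$ in momentum space, and $S=\vep|\bbT|+g_0\int(\bpsi_\ep\psi_\ep)^2$.
\item[(II)] $\psi_\ep=\rho_\ep*\psi$ and $S=\vep|\bbT|+g_0\ep^2\sum_x(\bpsi_\ep\psi_\ep)^2(x)$. The sum is over the centers of the squares of the grid $\ep\bbZ^2$.
\end{itemize}
The first is the cutoff of \cite{DiYu24}. The second is reflection positive.

An \emph{observable} $A$ is a polynomial in smeared fields $\psi^i_\pm(f)$ with $f\in C_0^\infty(\bbR^2)$. Its translate is $\tau_xA$. We put
\be
\sZ_N[A]=\int Ae^S\,d\mu_G,\qquad \sZ_N=\sZ_N[1],\qquad \av A_{N,\bbT}=\sZ_N[A]/\sZ_N .
\ee
The time reflection $\Theta$ is antilinear, reverses products, and sends $\psi(f)$ to $\psi(f')$ with $f'(x)=\overline{f(-x_0,x_1)}$.

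Constants $C,c>0$ may depend on $L$ and may change from line to line. They never depend on $n$, $N$ or the torus.

\subsection{Statement of the results}

\begin{thm}\label{thm1}
There are $L$ and $\la_*>0$ with the following property. Let $n\ge2$ and $0<\la\le\la_*$. For either cutoff and each $N\ge1$ there are $g_0>0$ and $\vep$, independent of the torus, such that the running coupling constant at unit length (section \ref{uv}) is $g_f=\la/\nu$, and the following hold.
\begin{enumerate}
\item On every torus $\sZ_N[A]$ converges as $N\to\infty$, for every observable $A$. The limit is the same for both cutoffs.
\item On every torus $|\sZ_N|\le e^{Cn\la|\bbT|}$. On the unit torus $|\log\sZ_N|\le Cn\la$. These two bounds include the periodic case.
\item On every antiperiodic torus $\bbT=\bbT_{a,b}$
\be\label{stab}
e^{-Cn|\bbT|}\le\sZ_N\le e^{Cn|\bbT|} .
\ee
This holds for all $N$ with cutoff (II), and hence in the limit with either cutoff.
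\end{enumerate}
\end{thm}

\begin{thm}\label{thm2}
There is $n_0$ such that for $n\ge n_0$ and $0<\la\le\la_*$ the limit
\be
\av A=\lim_{j\to\infty}\ \lim_{N\to\infty}\av A_{N,\bbT_{2^j,2^j}}
\ee
over antiperiodic tori exists for every observable. We have $\av A=\frac12(\om_+(A)+\om_-(A))$, where the normalized functionals $\om_\pm$ have the following properties.
\begin{enumerate}
\item They are invariant under translations, rotations and $O(2n)$. Also $\om_\pm(A\,\Theta A)\ge0$ if $A$ is supported in $x_0>0$.
\item The chiral transformation interchanges them, and $\om_+(\bphi\phi)=-\om_-(\bphi\phi)\neq0$ for a smeared field $\phi=\psi(f)$.
\item There is $m\ge e^{-C/\la}$ such that for all observables $A,A'$
\be\label{gap}
|\om_\pm(A\,\tau_xA')-\om_\pm(A)\,\om_\pm(A')|\le C_{A,A'}\,e^{-m|x|}.
\ee
Here $C_{A,A'}$ may depend on $n$ and $\la$.
\end{enumerate}
\end{thm}

\rems The second part of theorem \ref{thm1} contains the stability bound of \cite{DiYu24}. In the third part the torus may be much larger than the length at which the coupling stops being small. By (\ref{gap}), the Hamiltonian reconstructed from $\om_\pm$ has a unique vacuum and no other spectrum below $m$.

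\subsection{Interactions and norms}

A \emph{monomial} is an expression
\be
\mathsf m=\pa^{\al_1}\psi^{i_1}_{a_1}(x_1)\cdots\pa^{\al_p}\psi^{i_p}_{a_p}(x_p)\ \zeta(y_1)\cdots\zeta(y_q)
\ee
with $p$ even and $|\al_j|\le2$. The commuting external field $\zeta$ occurs only in the proof of proposition \ref{potential}. The \emph{dimension} of $\mathsf m$ is $p/2+\sum|\al_j|$, and $d(\mathsf m)$ is the diameter of the set of all its points.

A \emph{density} is a complex measure $v$ on monomials which is invariant under permutations of the flavors. It defines an \emph{interaction}, and has a norm, by
\be
V=\sum_{u\in\bbZ^2}\tau_u\int\mathsf m\,dv(\mathsf m),\qquad |v|_{h,\ka}=\frac1\nu\int h^pe^{\ka d(\mathsf m)}\,d|v|(\mathsf m).
\ee
Two densities define the same interaction if they give the same antisymmetrized distribution kernels and the same constant per unit area. Let $\|V\|_{h,\ka}$ be the infimum of $|v|_{h,\ka}$ over the densities of $V$. This gives a Banach space $\cG_{h,\ka}$. On a torus we sum over $u\in\bbZ^2/\Gamma$ and extend the fields by the boundary conditions. The same definition then gives a space $\cG_{h,\ka}(\bbT)$. All our operations are defined on kernels and estimated through densities.

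Periodicity and flavor symmetry have the following consequence.
\begin{itemize}
\item[(P)] For the measure $\sum_u\tau_u|v|$, consider the monomials of degree $p$ whose $j$th field has a given flavor and lies in a given unit square. Their mass is $\nu^{-1}$ times the mass of $|v|$ in degree $p$.
\end{itemize}
Thus a flavor can be summed like a position, and this makes the estimates uniform in $n$.

\subsection{Gaussian integrals}

Covariances are antisymmetric, translation invariant, and proportional to the identity in the flavor index. We call $C$ \emph{regular} if $\|\tilde C(p)\|\le c_0|p|^{-1}(1+|p|)^{-7}$. Here $c_0$ is an absolute constant, large enough for the covariances that occur below.

Splitting $\tilde C$ into two factors of equal size writes $\pa^\al_x\pa^\beta_yC(x-y)$, for $|\al|,|\beta|\le2$, as a scalar product of two vectors in $L^2(dp)$. Their norms are at most an absolute constant $\ga$. The same holds for $C^\bbT$, since the Riemann sums of $|p|^{-1}(1+|p|)^{-3}$ are uniformly bounded. By Gram's inequality and $\mathrm{Pf}^2=\det$, the integral of a product of $P$ fields is at most $\ga^P$. Write Gaussian convolution as $e^{\De_C}V=\int V(\cdot+\eta)d\mu_C(\eta)$. Then
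\be\label{gram}
\|e^{\pm\De_C}V\|_{h,\ka}\le\|V\|_{h+\ga,\ka},\qquad \Big|\int e^Vd\mu_{C^\bbT}\Big|\le\exp\big(\nu|\bbT|\,\|V\|_{\ga,0}\big).
\ee

\begin{lem}\label{fluct}
Let $C$ be regular with $|\pa^\al C(x)|\le c_1e^{-2\ka|x|}$ for $|\al|\le4$, and let $h\ge h'+3\ga$. There is a ball in $\cG_{h,\ka}$, with radius depending only on $c_1$ and $\ka$, on which the following hold.
\begin{enumerate}
\item The cumulant series of $\log e^{\De_C}e^V$ converges and defines a bounded analytic map into $\cG_{h',\ka}$. The same is true on every torus, where its exponential is $e^{\De_C}e^V$.
\item The results on the plane and on $\bbT$ differ by $\cO(e^{-\ka\ell/2}\|V\|_{h,\ka})$ in $\cG_{h',\ka/2}(\bbT)$.
\end{enumerate}
The bounds depend only on $c_1$ and $\ka$.
\end{lem}

\pr We use the tree formula \cite{AR98}, \cite{SW00}. The $q$th cumulant is
\be\label{tree}
\sum_{\tau}\int dP_\tau(s)\Big[\prod_{ij\in\tau}\De_C^{ij}\ \exp\Big(\sum_i\De_C^{i}+\sum_{i<j}s_{ij}\De_C^{ij}\Big)\prod_{i=1}^qV(\psi_i)\Big]_{\psi_i=\psi}.
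\ee
The sum is over trees on $\{1,\dots,q\}$. The operator $\De^{ij}_C$ contracts a field of copy $i$ with one of copy $j$, and $\De_C^i$ contracts within copy $i$. Each $P_\tau$ is a probability measure on positive semidefinite matrices with unit diagonal. Multiplication by such a matrix preserves the Gram bound.

Fix a tree with degrees $d_i$. At a vertex with $p$ fields the tree lines can be attached in $p!/(p-d_i)!$ ways. Each other field is either external or enters the Pfaffian. So the vertex has weight
\[
\frac{p!}{(p-d_i)!}(h'+\ga)^{p-d_i}\le d_i!\,\ga^{-d_i}(h'+2\ga)^p .
\]
The diameter $d$ of the set of all points is at most the sum of the diameters of the vertices and the lengths of the tree lines. We sum over positions and flavors starting from the leaves, using (P). Each line costs a constant $c_2$ depending on $c_1,\ka$. Cayley's formula gives $\sum_\tau\prod d_i!\le8^q(q-2)!$. Hence the $q$th term of the series has norm at most $8^q(c_2/\ga^2)^{q-1}\|V\|^q_{h'+2\ga,\ka}$.

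On a torus $C^\bbT(x)=\sum_{y\in\Gamma}\pm C(x+y)$. Monomials are even, so the sum over $y$ in a tree line combines with the sum over $\bbZ^2/\Gamma$ at the next vertex to give a sum over $\bbZ^2$. We obtain the same density as on the plane, except that $C^\bbT$ appears in the Pfaffian. So the same bound holds. The exponential of the series for $tV$ and $e^{\De_C}e^{tV}$ are analytic in $t$ with the same Taylor coefficients, so they agree.

For the second part, interpolate linearly between $C$ and $C^\bbT$ in the Pfaffian. The Gram bound persists. With $P$ fields, the derivative has at most $P^2$ terms, each containing one entry of $C^\bbT-C$. That entry is $\cO(e^{-\ka(\ell-d)/2})$. Half of the weight $e^{\ka d}$ and the spare $\ga$ in $h$ absorb $e^{\ka d/2}$ and $P^2$. \qed

\subsection{Scaling}

Fix $h=20\ga$. Put $\cG=\cG_{h,1}$, $\cG^+=\cG_{2h,2}$ and $\cG^-=\cG_{h/2,1/2}$, with norms $\|\cdot\|$ and $\|\cdot\|_\pm$. Define
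\[
(\cL V)(\psi,\zeta)=V(L^{-1/2}\psi(\cdot/L),\zeta(\cdot/L)).
\]
An interaction without $\zeta$ is \emph{local} if it is the integral over $x$ of a polynomial in the fields at $x$ whose terms have dimension $1$ or $2$. It is \emph{irrelevant} if it has a density with $|v|_{h/2,1/4}<\infty$ supported on dimensions at least $3$.

\begin{lem}\label{scale}
For $L\ge16$ we have $\|\cL V\|_+\le\cO(1)L^2\|V\|_-$, also on tori. On the plane, if $V\in\cG^-$ has no $\zeta$ and no constant term, then uniquely $V=\Loc V+E$ with $\Loc V$ local and $E$ irrelevant. Moreover
\[
\|\Loc V\|_+\le\cO(1)\|V\|_-,\qquad\|\cL E\|_+\le\cO(1)L^{-1}\|V\|_- .
\]
The constants $\cO(1)$ are independent of $L$.
\end{lem}

\pr A new unit square contains $L^2$ old ones. So a monomial of dimension $D$ gets a factor $L^{2-D}$ and its diameter is divided by $L$. The change of norm costs $4^p$, which $L^{-p/2}$ absorbs. This gives the first bound, and a bound $\cO(1)L^{-1}$ for irrelevant densities.

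Now translate each monomial so that its first point lies in $[0,1)^2$. Taylor expand those of dimension $1$ and $2$ about the center $x_c$ of this square, with integral remainders of dimension $3$. The remainders have at most two derivatives on any field, diameter at most $d+1$, and coefficients $\cO(1)(1+d)^2$. What is left is $\sum_uP(x_c+u)$ for a polynomial $P$ of dimension at most $2$. The same expansion shows that this differs from $\int P$ by an irrelevant term. The decomposition is unique, because $\cL^k$ multiplies local terms by $L^k$ or $1$ and sends irrelevant ones to zero. \qed
\medskip

By uniqueness, $\Loc$ commutes with translations and with the symmetries listed above. Invariants of $O(\nu)$ are polynomials in scalar products, and $\psi_\pm\cdot\psi_\pm=0$. So an $O(\nu)$ invariant interaction without $\zeta$ or constant term has the form
\be\label{coords}
U=\mu M+\la I+K+E,\qquad M=\int\bpsi\psi,\qquad I=\frac1\nu\int(\bpsi\psi)^2 .
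\ee
Here $K$ is a combination of the terms $\int\psi_a\cdot\pa_\mu\psi_{a'}$, and $E$ is irrelevant. In particular the pseudoscalar and vector couplings allowed in \cite{DiYu24} do not occur.

For such $U$ we use the norm $|\mu|+|\la|+\|K\|+\|E\|$, again written $\|U\|$. It is equivalent to the original norm uniformly in $n$ and $L$. Now fix $L$ so large that $\|\cL E\|\le\frac14\|E\|$. Then $\cL$ has norm $L$, and it has norm one on the subspace $\mu=0$.

\section{A single RG transformation}

Suppose $G_a=C+G_b$, where all three covariances are regular and $C$ has Gaussian decay. We integrate out $C$ in Wick ordered coordinates:
\be
F(U)=e^{\De_{G_b}}\log e^{\De_C}\exp\big(e^{-\De_{G_a}}U\big).
\ee
By (\ref{gram}) and lemma \ref{fluct}, $F$ is analytic from a ball in $\cG$ to $\cG^-$, and from a ball in $\cG^+$ to $\cG$. Its expansion is
\be\label{second}
F(U)=U+\cQ(U,U)+\cO(\|U\|^3),\qquad \cQ(U,U')=\tfrac12\big(e^{\De^{12}_{G_a}}-e^{\De^{12}_{G_b}}\big)U(\psi_1)U'(\psi_2)\Big|_{\psi_i=\psi}.
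\ee
The main case is $G_a=G_0$ and $G_b=G_1$, where
\[
\tilde G_0=e^{-p^2}\tilde G,\qquad \tilde G_1=e^{-L^2p^2}\tilde G,\qquad C_\pm(x)=G_\pm(x)\big(e^{-x^2/4L^2}-e^{-x^2/4}\big).
\]
We write $\wick U=e^{-\De_{G_0}}U$. Let $\nu e(U)$ be the constant term of $F(U)$ per unit area, and let $F'(U)$ be the rest. The RG transformation is
\be
\cR U=\cL F'(U).
\ee
It is analytic from a ball in $\cG$ to $\cG^+$. Its linear part is $\cL$, and $e(U)=\cO(\|U\|^2)$.

\begin{lem}\label{quad}
Apart from constants, $\Loc\cQ(K,X)=0$ for every local $X$ of the form (\ref{coords}), and $\Loc\cQ(I,I)=\beta I+K^{(2)}$ with
\be
\beta=\Big(1-\frac2\nu\Big)\frac{\log L}\pi,\qquad\|K^{(2)}\|\le C .
\ee
The constant term of $\cQ(M,M)$ is $\nu\log L/4\pi$ per unit area.
\end{lem}

\pr A single contraction with $K$ multiplies a field of $X$ by $p_\mu\tilde C(p)=\cO(p^2)$, so the result is irrelevant. A double contraction is a constant if $X$ is quadratic. If $X=I$ it contains the value at $0$ of $G_j*\pa_\mu G_j$, $j=0,1$. This function is odd, so the value is zero.

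The quartic part of $\cQ(I,I)$ comes from double contractions. Two lines of the same chirality leave four fields of the other chirality, and these have no invariant local part. For one line of each kind write $(\bpsi\psi)^2=\sum_{ij}J_+^{ij}J_-^{ij}$ with $J^{ij}=\psi^i\psi^j$. At constant fields, a single contraction of $J^{ij}$ with $J^{kl}$ is the covariance times
\[
T^{ijkl}=\de^{jk}J^{il}-\de^{ik}J^{jl}-\de^{jl}J^{ik}+\de^{il}J^{jk},
\]
and $\sum T_+^{ijkl}T_-^{ijkl}=4(\nu-2)(\bpsi\psi)^2$. Since $\int(|G_{0,+}|^2-|G_{1,+}|^2)=\log L/2\pi$, this gives $\beta$. The same integral gives the last statement. Chiral symmetry excludes $M$ from $\cQ(I,I)$. \qed
\medskip

We follow the flow on the plane, and then compare it with the exact flow on a torus. Let $U_k=\cR^kU_0$. Suppose the tori $\bbT_k=L^{-k}\bbT_0$ have integer periods, and let $\ell_k$ be their shorter sides. Given $V_0$ on $\bbT_0$ define
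\[
V_{k+1}=\cL\big(\log e^{\De_C}e^{V_k}-\nu e(U_k)|\bbT_k|\big).
\]
Since $G_1$ scales to $G_0$,
\be\label{exact}
\int e^{V_0}d\mu_{G_0}=\exp\Big(\nu|\bbT_0|\sum_{j<k}L^{-2j}e(U_j)\Big)\int e^{V_k}d\mu_{G_0}.
\ee

\begin{lem}\label{torus}
Suppose $\|U_j\|\le u$ for $j\le k$ with $u$ small, and $V_0-\wick{U_0}=\cO(ue^{-\ell_0})$ in $\cG_{h-\ga,1}(\bbT_0)$. Then for $k\ge1$ we have $V_k-\wick{U_k}=\cO(ue^{-\ell_k})$ in $\cG^+(\bbT_k)$.
\end{lem}

\pr The $\wick{U_k}$ satisfy the same recursion on the plane. By lemmas \ref{fluct} and \ref{scale} the norms $d_k$ of the differences satisfy $d_{k+1}\le Cd_k+Cue^{-\ell_k/2}$ while they are small. Hence $d_k\le C^kd_0+u\sum_{j\ge1}C^je^{-L^j\ell_k/2}=\cO(ue^{-\ell_k})$. \qed

\section{The ultraviolet flow}\label{uv}

Scale so that $\ep=1$. Both bare interactions are already Wick ordered, since the covariances vanish at coincident points. For cutoff (I) the covariance is $G_0$ and $U_0=\nu g_0I$. For cutoff (II) it is $\rho*\rho*G$. By the mean value property this equals $G$ for $|x|\ge1$, so $\rho*\rho*G-G_0$ has Gaussian decay. We integrate it out by one step $F$, without scaling, and call the nonconstant part $U_0$. In both cases
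\[
\la_0=\nu g_0+\cO((\nu g_0)^2),\qquad\|K_0\|\le C\la_0^2,\qquad\|E_0\|\le C\la_0 .
\]
Chiral symmetry gives $\mu_k=0$. By lemma \ref{quad} the flow is
\be\label{flow}
\begin{split}
\la_{k+1}&=\la_k+\beta\la_k^2+\la^*(U_k),\\
K_{k+1}&=K_k+\la_k^2K^{(2)}+K^*(U_k),\\
E_{k+1}&=\cL E_k+E^*(U_k).
\end{split}
\ee
The starred functions are analytic, and $E^*=\cO(\|U\|^2)$. Each of $\la^*,K^*$ is the sum of a bounded bilinear function of $(U,E)$ and a term $\cO(\|U\|^3)$. The running coupling constant is $g_k=\la_k/\nu$ for $k\geq1$. Put $t_j=(\la^{-1}+j)^{-1}$.

\begin{prop}\label{exist}
For $\la\le\la_*$ and $N\ge1$ there is $g_0$ with $\la_N=\la$, and for $k\le N$
\be\label{traj}
ct_{N-k}\le\la_k\le Ct_{N-k},\qquad\|K_k\|\le C\la_k,\qquad\|E_k\|\le C(\la_k^2+2^{-k}\la_0).
\ee
\end{prop}

\pr As long as $\la_j\le2\la_*$, we show inductively that
\[
\la_j\ge\tfrac12\la_0,\qquad\|K_j\|\le C_1\la_j,\qquad\|E_j\|\le C_2\la_j^2+C_32^{-j}\la_0 .
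\]
We take $C_3$ from the initial data and $C_1=1+4\|K^{(2)}\|/\beta$. Then we choose $C_2$ large, and finally $\la_*$ small. The bounds for $j<k$ give $\la_{j+1}^{-1}=\la_j^{-1}-\beta+\cO(\la_j+2^{-j})$. Hence
\[
\tfrac12\beta(k-j)-C\le\la_j^{-1}-\la_k^{-1}\le2\beta(k-j)+C .
\]
It follows that $\la_j\le\frac32\la_k$ and $\sum_{j<k}\la_j^2\le4\la_k/\beta$. Summing the second equation in (\ref{flow}) now gives the bound on $K_k$. The third equation gives the bound on $E_k$.

Increase $g_0$ from zero. While $\la_N\le\la$, all the $\la_k$ are at most $\frac32\la$, so the trajectory stays defined and depends continuously on $g_0$. Since $\la_N\ge\frac12\la_0$, the value $\la$ is reached. \qed

\begin{prop}\label{converge}
Take two such trajectories, with either cutoff, with the same $\la$, and with $N\le N'$ steps. For large $N$ and $j\le N/2$ we have $\|U_{N-j}-U'_{N'-j}\|\le C/N$.
\end{prop}

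\pr Label both trajectories by the number $j\le J=[N/2]$ of remaining steps. For large $N$ both have $\|U\|\le Ct_j$ and $\|E\|\le Ct_j^2$. Let $x_j,y_j,r_j$ be the norms of the differences of $\la,K,E$, and let $\xi_j$ be that of $1/\la$. Then $\xi_0=0$ and $x_j\le Ct_j^2\xi_j$. From (\ref{flow}) and Cauchy bounds,
\[
\begin{split}
r_{j-1}&\le\tfrac12r_j+Ct_j(x_j+y_j),\\
y_{j-1}&\le y_j+Ct_j(x_j+r_j)+Ct_j^2y_j,\\
\xi_j&\le\xi_{j-1}+C(x_j+y_j+r_j/t_j).
\end{split}
\]
The last line holds because one step changes $1/\la$ by $-(\beta+\la^*/\la^2)/(1+\beta\la+\la^*/\la)$.

Put $X=\max x_j/t_j$ and $Y=\max y_j$. The first line gives $r_j\le Ct_j(\la X+Y+t_J)$. The third line and $jt_j\le1$ then give $X\le C(\la X+Y+t_J)$. The second line and $\sum t_j^2\le2\la$ give $Y\le Ct_J+C\la(X+Y)$. For small $\la$ we conclude that $X+Y\le Ct_J$. \qed

\section{Ultraviolet stability bound}

\subsection{The continuum limit}

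Choose $\vep$ to cancel the constants removed in the steps above. These were computed on the plane, so $\vep$ does not depend on the torus. The steps change only the $\psi_\ep\psi_\ep$ entry of the joint covariance of $\psi_\ep$ and the fields in $A$. In the original units, lemma \ref{torus} therefore gives
\be\label{unit}
\sZ_N[A]=\int Ae^{V_N}d\mu_{\mathsf G},\qquad V_N=\wick{U_N}+\cO(\la e^{-\ell}).
\ee
Here $\mathsf G$ is the joint covariance with that entry replaced by $G_0$. Its mixed entries have the form $\tilde G(p)k(\ep p)\tilde f(p)$, with $|k|\le1$ and $k(0)=1$.

Put $\|f\|_*=C\sup(1+|p|)^7|\tilde f(p)|$. Let $\|A\|_*$ be the infimum of $\sum|\textrm{coefficient}|\prod\|f\|_*$ over all expansions of $A$. Represent the four blocks of $\mathsf G$ separately as scalar products, and take the direct sum. The vectors for the fields in $V_N$ then have norm at most $2\ga$, and those for $\psi(f)$ have norm at most $\|f\|_*$. Hence
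\be\label{crude}
|\sZ_N[A]|\le\|A\|_*\,e^{C\nu\la|\bbT|}.
\ee

Fix $j$. By proposition \ref{converge} and lemma \ref{torus}, the interactions on the torus $j$ steps before the end differ, for two trajectories, by $\cO(1/N)+\cO(e^{-L^j})$. The remaining steps multiply this by at most $C^j$. Letting $N\to\infty$ and then $j\to\infty$ shows that $V_N$ converges, with the same limit for both cutoffs. The entries of $\mathsf G$ also converge. Dominated convergence in (\ref{unit}) proves the first part of theorem \ref{thm1}.

On a fixed torus $G_0^\bbT$ is the (anti)periodization of a smooth kernel of compact support. To see this, multiply it by an even bump function whose translates sum to one. This property and the Gram bound are all that the torus part of lemma \ref{fluct} uses. So
\be\label{small}
|\log\sZ_N|\le C\nu\la\qquad\textrm{on tori with sides at most }2 .
\ee
With (\ref{crude}) this proves the second part.

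\subsection{The transfer matrix}\label{transfer}

From now on we use cutoff (II) and antiperiodic tori $\bbT_{a,b}$ unless stated otherwise. A \emph{block} $\sq$ is a square of the grid $\frac14\bbZ^2$.

Let $H_b$ be the free Hamiltonian on a circle of length $b$, acting on the Fock space of Hermitian fields with $\{\psi(x_1),\psi(y_1)\}=\de(x_1-y_1)$. We fix its ground state energy as in the appendix. Then $z(a,b)=\Tr e^{-aH_b}$ is symmetric in $a,b$, and
\be\label{zbound}
|\log z(a,b)|\le C\nu(a/b+b/a).
\ee
Put $\cZ[A]=z\,\sZ_N[A]$ and $\cZ(a,b)=\cZ[1]$.

A polynomial in fields supported in a strip of height $t$ defines an operator, namely the time ordered product with free propagation across the strip. It is trace class, since fields smeared in space are bounded. Stacking strips multiplies the operators, and reflecting a strip gives the adjoint. For $t=a$, Wick's theorem shows that the trace is $z$ times the Gaussian integral. Indeed the two-point function of the trace solves the Dirac equation with the same boundary conditions as $G^\bbT$.

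Each term of $S$ is supported in one $\ep$-square. For $t$ a multiple of $\frac14$, let $T^t[A]$ be the operator of $Ae^{S(\textrm{strip})}$, and put $T^t=T^t[1]$. This is an even power of the self-adjoint operator for one row of $\ep$-squares. So the $T^t$ are powers of a positive operator $T=T_b$, and
\be
\cZ(a,b)=\Tr T_b^a=\cZ(b,a).
\ee
The second equality follows from a rotation by $\pi/2$.

Let $R$ be the unitary operator implementing the chiral transformation. It commutes with $T$. Define the twisted partition function $\cZ'(a,b)=\Tr(RT_b^a)$, and similarly $\cZ'[A]$. This is the integral in which $\psi_-$ is periodic in time. Slicing it in the other direction, with the normalization of the appendix, gives
\be\label{twist}
\cZ'(a,b)=\Tr\tilde T_a^b .
\ee
Here $\tilde T_a\ge0$ is the transfer matrix on a circle of length $a$ on which $\psi_-$ is periodic.

\begin{lem}\label{chess}
Tile $\bbT_{a,b}$ by $q$ congruent rectangles $Q$ made of blocks, with an even number in each direction. Let $A_Q$ be supported in $Q$, and let $A_Q^\#$ be the product of its successive mirror images in all the tiles. Then
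\be
\Big|\cZ\Big[\prod A_Q\Big]\Big|,\ \Big|\cZ'\Big[\prod A_Q\Big]\Big|\ \le\ \prod_Q|\cZ[A_Q^\#]|^{1/q}.
\ee
\end{lem}

\pr Let $X_1,\dots,X_k$ be the operators of the rows. H\"older's inequality for traces bounds both left sides by $\prod_i(\Tr(X_i^*X_i)^{k/2})^{1/k}$. Each trace is an untwisted integral in which one row is repeated by reflection. Apply the same inequality to its columns. \qed

\subsection{The lower bound}

The function $\log\cZ(a,b)$ is convex in each variable, because $T\geq0$. It is at most $C\nu ab$ by (\ref{crude}) and (\ref{zbound}). For $a\ge2$ convexity gives
\[
\log\cZ(a,b)\ge(a-1)\log\cZ(2,b)-(a-2)\log\cZ(1,b).
\]
The same inequality in $b$, together with (\ref{small}), gives $\log\cZ(a,b)\ge-C\nu b$ for $a=1,2$. Hence $\log\cZ(a,b)\ge-C\nu ab$ in general. With (\ref{zbound}) this is (\ref{stab}), and theorem \ref{thm1} is proved.

\section{The infrared flow}

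It suffices to prove theorem \ref{thm2} for trajectories that end with $\la\in[\frac12\la_*,\la_*]$, with bounds uniform in that interval. Indeed for smaller $\la$ we can continue the flow for $k_0\le C/\la$ steps until it enters the interval, and change the unit of length by $L^{k_0}$. By proposition \ref{converge} the same $k_0$ works for all large $N$.

\subsection{The block field}

Let $\phi$ be the step function whose value on a block is the value of $\rho_{1/4}*\psi$ at its center. This value is supported in the block. For a step function $\si$ define
\be
W(\si)=\exp\Big(-\frac\nu{4\la}\int\si^2\Big)\ \cZ\Big[\exp\Big(\int\si\,\bphi\phi-\frac\la\nu\int(\bphi\phi)^2\Big)\Big].
\ee
Define $W'(\si)$ in the same way with $\cZ'$. A Gaussian integration over real $\si$ gives the exact formulas
\be\label{HS}
\cZ=\int W(\si)\,d\si,\qquad\cZ'=\int W'(\si)\,d\si,\qquad d\si=\prod_\sq\Big(\frac\nu{64\pi\la}\Big)^{1/2}d\si_\sq .
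\ee
Inserting factors $\si_\sq$ in distinct blocks amounts to inserting factors $2\la\Phi_\sq$, where $\Phi_\sq=\nu^{-1}(\bphi\phi)_\sq$. We have $W(-\si)=W(\si)$. We do not need $W$ to be positive.

In (\ref{unit}) regard $\rho_{1/4}*\psi$ as a second field. Subtract $G_0$ from all four entries of $\mathsf G$. The difference is regular, and by the mean value property it has Gaussian decay uniformly in $N$. So we can integrate it out by one step $F$, without scaling. Afterwards the two fields have identical covariances and can be identified. The new terms in $W$ are already Wick ordered. Call the result $U_0(\si)$, with constant term $\nu e_{-1}(\si)$ removed. We restart the count of steps and put
\[
U_k(\si)=\cR^kU_0(\si),\qquad e_k(\si)=e(U_k(\si)).
\]
This makes sense for small $\si$ of period one. Lemma \ref{torus} and (\ref{exact}) apply.

The local part of the new quartic term is $-\la I$, and it cancels the $\la I$ in $U_N$. Thus $U_0(0)$ has coupling constant $\cO(\la^2)$, while its other components are $\cO(\la)$. We follow the flow for
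\[
\bar k=\lceil4/(\la\log L)\rceil
\]
steps, so that $\la\bar k\le C$ and $L^{-\bar k}\le e^{-4/\la}$.

\subsection{Constant mass}

Let $\si=s$ be a complex constant. We compare with the free flow $U^0_k(s)=\cR^k(sM)$, whose constants are $e_k^0(s)$.

\begin{lem}\label{mass}
There is $r>0$ such that for small $\la$ and $k\le\bar k$, the interactions $U_k(s)$ and $U^0_k(s)$ are analytic in $|s|\le rL^{-k}$ and have norm at most $Cr$. Moreover $\|U_k(0)\|\le C\la$ and
\be\label{diff}
\|U_k(s)-U_k^0(s)\|\le C(\la+2^{-k}).
\ee
\end{lem}

\pr First let $s=0$. Denote the coordinates of $U_k(0)$ by $\la_k,K_k,E_k$. We claim that
\[
|\la_k|\le C\la^2,\qquad\|K_k\|\le C\la,\qquad\|E_k\|\le C(\la^2+2^{-k}\la).
\]
Given these bounds, (\ref{flow}) shows that the increments of $\la_k$ and $K_k$ are $\cO(\la^3+2^{-k}\la^2)$. Their sum over $\bar k$ steps is $\cO(\la^2)$. So the claim follows by induction.

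Next write $L^{-k}\pa_sU_k(0)=\mu_kM+Y_k$, where $Y_k$ has no $M$ component. Initially $\mu_0=1+\cO(\la)$ and $\|Y_0\|\le C$. Linearize $\cR$ at $U_k(0)$, and use $\Loc\cQ(K_k,M)=0$. This gives
\[
\begin{split}
\|Y_{k+1}\|&\le L^{-1}\|Y_k\|+C\la(|\mu_k|+\|Y_k\|),\\
|\mu_{k+1}-\mu_k|&\le C(\la^2+2^{-k}\la)|\mu_k|+C\la\|Y_k\| .
\end{split}
\]
Hence $\|Y_k\|\le C(\la+2^{-k})$ and $\mu_k=1+\cO(\la)$. For the free flow $U_k^0(0)=0$, $\mu_k=1$ and $Y_k=0$.

Finally put $x=sL^k$, and let $X_k(x)$ be the part of $U_k$ of order at least two in $x$. Take supremum norms over $|x|\le r$, and assume $\la\le r$. One step replaces $x$ by $x/L$. This gains $L^{-2}$ on $X_k$ by the Schwarz lemma, while $\cL$ has norm $L$. Thus
\[
\|X_{k+1}\|\le L^{-1}\|X_k\|+C(r+\|X_k\|)^2 .
\]
For small $r$ this gives $\|X_k\|\le Cr^2$, and the same bound holds for the free flow. The difference $\de X_k$ of the two satisfies
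\[
\|\de X_{k+1}\|\le(L^{-1}+Cr)\|\de X_k\|+C(\la+2^{-k}).
\]
This proves (\ref{diff}). \qed
\medskip

The constants $e_k,e_k^0$ are even in $s$. Put $d_k=e_k-e_k^0$ and
\[
e_*=e_{-1}(0)+\sum_{k<\bar k}L^{-2k}e_k(0).
\]
Apply Cauchy bounds to (\ref{diff}), and use $e_k(0)=\cO(\la^2)$. For $j\le\bar k$ and $|s|\le rL^{-j}$ we find
\be\label{dsum}
e_{-1}(s)+\sum_{k<j}L^{-2k}d_k(s)=e_*+b_js^2+\cO\big((\la+2^{-j})L^{-2j}\big).
\ee
The real coefficient satisfies $|b_j|\le C\sum_{k\leq\bar k}(\la+2^{-k})\le C$. By lemma \ref{quad} we have $e_k^0=x^2\log L/4\pi+\cO(x^4)$, so
\be\label{freesum}
\sum_{k<j}L^{-2k}e^0_k(s)=s^2\Big(\frac{j\log L}{4\pi}+\cO(1)\Big).
\ee

\subsection{The effective potential}

\begin{prop}\label{potential}
If $\la_*$ is small enough there are $c,C$ and a power of two $\ell_*$, depending on $\la_*$, with the following property. There are $\si_*\in[c,C]$ and a real $u_*$ such that on all tori whose sides are multiples of $\ell_*$:
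\begin{enumerate}
\item For every real constant $s$,
\[
|W(s)|\le\exp\Big(-\nu|\bbT|\big(u_*+c(|s|-\si_*)^2-Ce^{-c\ell}\big)\Big).
\]
\item Suppose $\si$ is constant in one direction, and repeats the real values $s_1,s_2,s_2,s_1$ in the other. If $|s_1-\si_*|\le c$ and $|s_2+\si_*|\le c$, then $|W(\si)|\le\exp(-\nu|\bbT|(u_*+c))$.
\item For a step function $\eta$ with $\|\eta\|_\infty\le c$,
\[
-\nu^{-1}\log W(\si_*+\eta)=u_*|\bbT|+\tfrac12(\eta,H^\bbT\eta)+|\bbT|\,\cO\big(\|\eta\|_\infty^3+e^{-c\ell}\big).
\]
Here $H^\bbT$ is the periodization of a real, symmetric, translation invariant matrix $H$ on the blocks of the plane, with $|H(x)|\le Ce^{-c|x|}$ and $H\ge c$.
\end{enumerate}
\end{prop}

\pr Put $m_0=e^{-\pi/\la}$ and $u^\bbT(\si)=-(\nu|\bbT|)^{-1}\log|W(\si)|$. In the first three parts of the proof, constants written $C$ do not depend on $\la$. We take $\ell_*$ to be a large multiple of $L^{\bar k}$, chosen last.
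\medskip

\noindent\textbf{Part I: rough bounds.} For real $|s|\le r$, stop the flow at the largest $j\le\bar k$ with $|s|\le rL^{-j}$. Bound the remaining integral by (\ref{gram}), at a cost $CL^{-2j}\le Cs^2+Ce^{-8/\la}$. Using (\ref{dsum}), (\ref{freesum}) and (\ref{zbound}) we get
\be\label{rough}
u^\bbT(s)\ge-e_*+\frac{s^2}{4\pi}\Big(\log\frac{|s|}{m_0}-C\Big)-Ce^{-8/\la}-C\ell^{-2}.
\ee
For $|s|\ge r$ we use (\ref{crude}) instead. It gives $u^\bbT(s)\ge s^2/4\la-C(1+|s|)\ge s^2/8\la$.
\medskip

\noindent\textbf{Part II: the window.} Let $C_w$ be a large constant, fixed before $\la_*$. Consider complex $s$ with
\[
(2C_w)^{-1}<|s|/m_0<2C_w,\qquad|\arg s|<\pi/8 .
\]
Let $j$ be the largest integer with $2C_wm_0\le rL^{-j}$. For small $\la$ we have $j<\bar k$ and $2^{-j}\le\la$. The variable $x=sL^j$ lies in a compact subset of the right half plane that depends only on $C_w$.

Let $V_j$ and $V_j^0$ be the interacting and free flows on the torus. The second is quadratic, and we absorb it into the measure. By (\ref{exact}) for both flows, $e^{\nu|\bbT|s^2/4\la}W(s)$ equals
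\be\label{factor}
\Big[z\int e^{sM}d\mu_{G_0}\Big]\ \exp\Big(\nu|\bbT|\Big(e_{-1}+\sum_{k<j}L^{-2k}d_k\Big)\Big)\ \int e^{V_j-V_j^0}d\mu_{G^x}.
\ee
To compute the new covariance $G^x$, put
\[
\chi=e^{-p^2/L^{2j}},\qquad\tilde w=(\chi-e^{-p^2})\tilde G,\qquad J=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.
\]
The kernel of $V_j^0$ is $(1-xJ\tilde w)^{-1}xJ$. Since $(J\tilde G)^2=-1/p^2$, we find
\be
\tilde G^x=e^{-p^2}\,\frac{p^2\tilde G-x\chi J}{p^2+x^2\chi^2}\,(1-xJ\tilde w).
\ee
This is at most $\cO(1)e^{-p^2}/|p|$, so $G^x$ is regular. Also $p^2\tilde G$ and $\tilde w$ are entire. So $\tilde G^x$ is analytic and rapidly decreasing in a strip whose width depends only on $C_w$. Hence $G^x$ and its derivatives decay exponentially, uniformly in $j$.

By (\ref{diff}) and lemma \ref{torus}, $V_j-V_j^0=\cO(\la)$. So for small $\la$ lemma \ref{fluct} applies to the last factor of (\ref{factor}). Its logarithm per flavor and per unit area of $\bbT$ is $\cO(\la L^{-2j})$, and it approaches its value on the plane exponentially fast in $\ell$. The first factor is evaluated in (\ref{massive}) of the appendix. With (\ref{dsum}) we obtain
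\[
W(s)=\exp\big(-\nu|\bbT|(u(s)+\cO_\la(e^{-c_\la\ell}))\big),
\]
where $u$ is analytic, real for real $s$, and
\be\label{well}
u(s)=-e_*+\frac{s^2}{4\pi}\Big(\log\frac s{m_0}-\xi\Big)+\cO_{C_w}(\la m_0^2).
\ee
The real constant $\xi$ satisfies $|\xi|\le C$, independently of $C_w$.

The middle term of (\ref{well}) has a unique minimum on $s>0$, at $s_0=m_0e^{\xi-1/2}$. Its value there is $-s_0^2/8\pi$ and its second derivative is $1/2\pi$. Choose $C_w$ so large that $s_0/m_0\in[2/C_w,C_w/2]$, and so that the middle term of (\ref{rough}) is at least $s^2/4\pi-s_0^2/32\pi$ when $|s|/m_0\notin[1/C_w,C_w]$. Then choose $\la_*$ small.

By Cauchy bounds the error in (\ref{well}) is small in $C^2$, in the variable $s/m_0$. So on $[m_0/C_w,C_wm_0]$ the function $u$ has a unique minimum $u_*$, at a point $\si_*$ near $s_0$. We have $u''(\si_*)\ge1/4\pi$ and $u_*\le-e_*-s_0^2/16\pi$. Together with part I this proves the first statement.
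\medskip

\noindent\textbf{Part III: stripes.} Take $(s_1,s_2)=(t,-t)$, and call the corresponding interactions $U_k[t]$. They are invariant under the chiral transformation combined with a translation by half a period. So they have no $M$ component, and on such interactions $\cL$ has norm one. While the norms are at most $Cr$ we therefore have
\[
\|U_{k+1}[t]-U_{k+1}[0]\|\le2\|U_k[t]-U_k[0]\| .
\]
Thus the $k$th constant is analytic and bounded for $|t|\le r2^{-k}$. It is even in $t$, so it differs from $e_k(0)$ by at most $C4^kt^2$. Since $\si_*\le r2^{-\bar k}$, we can take $t=\si_*$ and run all $\bar k$ steps. We get
\[
u^\bbT\ge-e_*+\si_*^2\Big(\frac1{4\la}-C\Big)-Ce^{-8/\la}-C\ell^{-2}\ge-e_* .
\]
Changing $s_1,s_2$ by $\de$ changes all these interactions by at most $C^{\bar k}\de$. This proves the second statement.
\medskip

\noindent\textbf{Part IV: the Hessian.} Put $\si=\si_*+c_3\zeta$, where $\zeta$ is the external field in our monomials, evaluated at the centers of blocks. Choose $c_3$ with $C^{\bar k}c_3\le\la$, where $C$ is the Lipschitz constant of $\cR$. Then the flow stays within $\cO(\la)$ of the flow for $\si=\si_*$, and part II applies unchanged.

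It shows that for complex $\|\zeta\|_\infty\le1$, the function $-\nu^{-1}\log W$ is the periodization of a fixed power series in $\zeta$, up to $\cO(|\bbT|e^{-c\ell})$. The kernels of this series are summable with an exponential weight. They are invariant under block translations because $W$ is. The constant term is $u_*|\bbT|$, and the linear term vanishes because $u'(\si_*)=0$. This gives the expansion.

For real $\si$ near $\si_*$, lemma \ref{chess} gives $|\bbT|u^\bbT(\si)\ge\frac1{16}\sum_\sq u^\bbT(\si_\sq)$. Equality holds at $\si=\si_*$. So the Hessian of the left side there is at least $\frac1{16}(u^\bbT)''(\si_*)$. Letting the torus grow gives $H\ge\frac1{16}u''(\si_*)$. \qed

\section{The mass gap}

From now on $\la_*$ is fixed, constants may depend on it, and $n$ is large.

\subsection{A torus of logarithmic size}

Let $\ell_0$ be a power of two between $C_4\log\nu$ and $2C_4\log\nu$. We take $C_4$ so large that the errors $Ce^{-c\ell_0}$ in proposition \ref{potential} are at most $\nu^{-2}$. By lemma \ref{chess}, on every torus whose sides are multiples of $\ell_0$,
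\be\label{envelope}
|W(\si)|,\ |W'(\si)|\le\exp\Big(|\bbT|-\nu\int\big(u_*+c(|\si|-\si_*)^2\big)\Big).
\ee

\begin{prop}\label{laplace}
There is $f=-\nu u_*+\cO(1)$ such that for $a,b\in\{\ell_0,2\ell_0\}$
\be\label{seed}
|\cZ(a,b)e^{-fab}-2|\le\de,\qquad\cZ'(a,b)e^{-fab}\le\de
\ee
with $\de=\nu^{-1/6}$. On these tori $\av{\Phi_\sq\Phi_{\sq'}}=(\si_*/2\la)^2+\cO(\de)$ for $\sq\ne\sq'$.
\end{prop}

\pr Note that $|\bbT|=\cO(\log^2\nu)$. We split the integral (\ref{HS}) into three regions.

In the first, all the $\si_\sq$ are within $\nu^{-2/5}$ of $\si_*$, or all are that close to $-\si_*$. By the third part of proposition \ref{potential}, $W$ is Gaussian there up to a factor $1+\cO(|\bbT|\nu^{-1/5})$. The tails of the Gaussian are $\cO(|\bbT|e^{-c\nu^{1/5}})$. So each sign contributes
\[
e^{-\nu u_*|\bbT|}\det(32\la H^\bbT)^{-1/2}\big(1+\cO(|\bbT|\nu^{-1/5})\big).
\]
The Fourier transform of $H$ is positive and analytic, so its logarithm is analytic in a strip. Hence the logarithm of the determinant is a constant times $|\bbT|$, up to $\cO(|\bbT|e^{-c\ell_0})$. This error is at most $1/\nu$ if $C_4$ is large. This defines $f$.

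In the second region some $|\si_\sq|$ differs from $\si_*$ by more than $\nu^{-2/5}$. By (\ref{envelope}) it contributes at most $e^{-\nu u_*|\bbT|}C^{|\bbT|}e^{-c\nu^{1/5}}$, which is negligible.

In the third region all the $\si_\sq$ are close to $\pm\si_*$, and two adjacent blocks have opposite signs. Tile the torus by dominoes so that this pair is one of them, and use lemma \ref{chess}. We estimate that domino by the second part of proposition \ref{potential}, and the others by (\ref{envelope}). The contribution is at most $e^{-\nu u_*|\bbT|}\nu^{C|\bbT|}e^{-c\nu}$, which is again negligible. Inserting $\si_\sq\si_{\sq'}$ in the three regions gives the last statement.

For $\cZ'$ the second region is treated in the same way. Elsewhere consider one column of blocks. Moving the last row through $R$ makes it the first row and reverses the sign of $\si$ on it. After at most two such moves, the column contains a pair of opposite signs which is a domino of the standard tiling. So the estimate for the third region applies to all remaining configurations. \qed

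\subsection{Doubling}

Let $\La_\pm(b)$ be the largest eigenvalues of $T_b$ in the sectors $R=\pm1$.

\begin{lem}\label{doubling}
Suppose (\ref{seed}) holds for $a,b\in\{\ell,2\ell\}$, with $\de$ smaller than an absolute constant.
\begin{enumerate}
\item For every integer $b\in[\ell,64\ell]$ we have $(\La_\pm(b)e^{-fb})^\ell=1+\cO(\de)$. The sum of $(\La e^{-fb})^\ell$ over all other eigenvalues $\La$ of $T_b$, with multiplicity, is $\cO(\de)$.
\item (\ref{seed}) holds for $a,b\in\{2\ell,4\ell\}$, with $\de'=\cO(\de^2)$ and some $f'=f+\cO(\de/\ell^2)$.
\end{enumerate}
\end{lem}

\pr The traces of $T_b^a$ in the two sectors are $\frac12(\cZ\pm\cZ')$. Suppose (\ref{seed}) holds with error $\cO(\de)$ for some $b$ and for $a=\ell,2\ell$. Then in each sector the numbers $x_i=(\La_ie^{-fb})^\ell$ satisfy $\sum x_i=1+\cO(\de)$ and $\sum x_i^2=1+\cO(\de)$. The largest is at least $\sum x_i^2/\sum x_i$. So it is $1+\cO(\de)$ and the others sum to $\cO(\de)$.

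This proves the first statement for $b=\ell,2\ell$. It follows that $\cZ(b,a)e^{-fab}=2+\cO(\de)$ for $a\in\{\ell,2\ell\}$ and all $b\in[\ell,64\ell]$. Recall that $\cZ(b,a)=\cZ(a,b)$. Also, by (\ref{twist}),
\be\label{tw}
\cZ'(a,b)\le\cZ'(a,\ell)^{b/\ell}\le\de^{b/\ell}e^{fab}.
\ee
So the preceding argument applies to all these $b$.

Now let $a,b\in\{2\ell,4\ell\}$. By the first statement,
\[
\cZ(a,b)=\La_+^a+\La_-^a+\cO(\de^2)e^{fab},\qquad\cZ'(a,b)=\La_+^a-\La_-^a+\cO(\de^2)e^{fab}.
\]
Taking $a=2\ell$ in (\ref{tw}) shows that $(\La_-/\La_+)^{2\ell}=1+\cO(\de^2)$. Hence
\[
\cZ(a,b)=2\La_+(b)^a(1+\cO(\de^2)),\qquad\cZ'(a,b)=\cO(\de^2)\La_+(b)^a .
\]
The identity $\cZ(2\ell,4\ell)=\cZ(4\ell,2\ell)$ gives $\La_+(4\ell)^{2\ell}=\La_+(2\ell)^{4\ell}(1+\cO(\de^2))$. So we can take $f'=(2\ell)^{-1}\log\La_+(2\ell)$. \qed
\medskip

We iterate the lemma with $\ell_j=2^j\ell_0$, starting from proposition \ref{laplace}. The errors satisfy $\de_j\le\nu^{-2^j/7}$. Put
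\be
m=\frac{\log\nu}{14\,\ell_0}\ge\frac1{28\,C_4},\qquad\La=\max\La_\pm .
\ee
For $b\in[\ell_j,64\ell_j]$, the operator $T_b$ has two nearly equal top eigenvalues, one in each sector. All its other eigenvalues are at most $e^{-m}\La$. Also $\La\ge e^{(f-1)b}$. These bounds are uniform in $N$.

We call the two top eigenvectors the \emph{vacua}. Each is simple in its sector. The group $SO(\nu)$ commutes with $T$ and $R$ and has no nontrivial characters, so the vacua are invariant under it. In particular they have even fermion number, since $-1\in SO(\nu)$.

The reflection $x_1\to-x_1$, $\psi_+\leftrightarrow\psi_-$ commutes with $T$, and it commutes with $R$ on the even subspace. It conjugates the unit spatial translation to its inverse. So the unit translation is $\pm1$ on each vacuum, and even translations fix both.

\subsection{The infinite volume limit}

\begin{lem}\label{norm}
Let $A$ be supported in a square with integer corners and side $d$, a power of two. Let $b\ge\ell_0$ be a multiple of $2d$ and of $\ell_0$. Then $\|T_b^d[A]\|\le C_A\La^d$ with $C_A=\|A\|_*e^{C\nu d^2}$. If $A$ is a product of one or two factors $\Phi_\sq$ in distinct blocks, we can take $C_A=C$, independently of $n$ and $d$.
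\end{lem}

\pr With $X=T^d[A]$ we have $\|X\|^{2q}\le\Tr(X^*X)^q$. This is an integral on $\bbT_{2qd,b}$ with $2q$ mirror images of $A$. By lemma \ref{chess}, (\ref{crude}) and (\ref{stab}), it is at most $C_A^{2q}\cZ(2qd,b)$. Now let $q\to\infty$.

For the last statement take the blocks as tiles, with $2qd$ a multiple of $\ell_0$. By (\ref{envelope}),
\[
\Big|\cZ\Big[\prod_\sq\Phi_\sq\Big]\Big|\le C^{|\bbT|}e^{-\nu u_*|\bbT|}.
\]
Since $\cZ\ge e^{(f-1)|\bbT|}$, the right side is at most $C^{|\bbT|}\cZ$. \qed
\medskip

Let $\pi_b(A)$ be the $2\times2$ matrix of $T_b^d[A]/\La^d$ between the vacua. It vanishes if $A$ has odd degree. Let $d\le\ell_j$, and let $a,b\in[2\ell_j,64\ell_j]$ be multiples of $2d$ and $\ell_0$. By lemmas \ref{doubling} and \ref{norm},
\be\label{twostate}
\av A_{N,\bbT_{a,b}}=\tfrac12\tr\pi_b(A)+\cO(C_A\de_j),\qquad\frac{\cZ'[A]}{\cZ}=\tfrac12\tr(R\pi_b(A))+\cO(C_A\de_j).
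\ee
The matrix $\pi_b(A)$ does not depend on $a$, and the two directions can be interchanged. Changing one side at a time, we see that the expectations on all these tori agree up to $\cO(C_A\de_j)$. So they converge to a limit $\av A_N$ as $j\to\infty$, uniformly in $N$.

From now on $b=2\ell_j$, and $o(1)$ refers to $j\to\infty$. Let $x=(t,y)$, with $t>d$ an integer and $y$ even. The gap gives
\be\label{product}
\pi_b(\tau_xA'\cdot A)=\pi_b(A')\pi_b(A)+\cO(C_AC_{A'}e^{-m(t-d)})+o(1).
\ee

Write $\Phi=\Phi_\sq$ for a fixed block. The operator $T^{1/4}[\Phi]$ is self-adjoint and anticommutes with $R$. So after a choice of phases
\[
\pi_b(\Phi)=\Sigma_b\,\si^1+o(1),\qquad\Sigma_b\ge0,\qquad\si^1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
By (\ref{product}), $\av{\Phi\,\tau_x\Phi}_N=\Sigma_b^2+\cO(e^{-mt})+o(1)$ for every $t$. Hence $\Sigma_b$ converges to a limit $\Sigma_N$.

To bound it below take $x=(\ell_0/2,0)$, for which $e^{-mt}=\nu^{-1/28}$. By (\ref{twostate}), $\av{\Phi\,\tau_x\Phi}_N$ differs by $\cO(\de_0)$ from its value on the torus of side $2\ell_0$. Proposition \ref{laplace} then gives
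\be\label{order}
\Sigma_N^2=(\si_*/2\la)^2+\cO(\nu^{-1/28})\ge c .
\ee

Next we show that $\tr(R\pi_b(A))\to0$ for every $A$. Apply H\"older's inequality to $\cZ'[A]$ on $\bbT_{b,b}$ in the representation (\ref{twist}). Estimate the factor that contains $A$ by lemma \ref{chess}. This gives
\[
|\cZ'[A]|/\cZ\le C_A(\cZ'/\cZ)^{1-d/b}\to0 ,
\]
and the claim follows from (\ref{twostate}).

If $A$ is chirally even then $\pi_b(A)$ is diagonal, so it converges to $\av A_N$ times the identity. If $A$ is chirally odd then $\pi_b(A)$ is off diagonal. Apply the claim to $\tau_x\Phi\cdot A$, and use (\ref{product}) and (\ref{order}). We find that the two off diagonal entries agree in the limit, and that they converge to
\be\label{omegaprime}
\om'_N(A)=\Sigma_N^{-1}\lim_{t\to\infty}\av{\tau_x\Phi\cdot A}_N .
\ee
Put $\om'_N=0$ on chirally even observables. Then in all cases
\be
\pi_b(A)\to\av A_N+\om_N'(A)\,\si^1 .
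\ee
Define $\om_{N,\pm}=\av\cdot_N\pm\om'_N$. These are the limits of the expectations in the two eigenvectors of $\si^1$, so they are reflection positive. They are $O(\nu)$ invariant by (\ref{omegaprime}), and the chiral transformation interchanges them. They satisfy $\om_{N,\pm}(\Phi)=\pm\Sigma_N$. By (\ref{product}) they satisfy (\ref{gap}) for $x=(t,y)$ as above, with $t$ in place of $|x|$.

\subsection{Completion of the proof}

On each torus the expectations converge as $N\to\infty$, by theorem \ref{thm1}. The limits $j\to\infty$ and $t\to\infty$ above are uniform in $N$. Hence $\av A_N$, $\Sigma_N$ and $\om_N'(A)$ converge to limits $\av A$, $\Sigma>0$ and $\om'(A)$, and $\av A$ is the limit in theorem \ref{thm2}. The functionals $\om_\pm=\av\cdot\pm\om'$ inherit all the properties just listed.

It remains to prove Euclidean invariance. Then (\ref{gap}) follows in all directions, since $\|\cdot\|_*$ is invariant under Euclidean motions. By lemma \ref{norm} our functionals are continuous when such motions act on $A$.

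Cutoff (I) is translation invariant, so $\av\cdot$ is translation invariant. For rotations let $s=2\ell_j$, and consider the torus with generators $s(3,4)$ and $s(-4,3)$. Its lattice is also generated by $(0,25s)$ and $(s,18s)$, and the fields are antiperiodic along both. With cutoff (II), expectations on it are therefore normalized traces of $T^d[A]T^{s-d}$ on a circle of length $25s$, with a translation by $18s$ inserted. This translation fixes the vacua. So (\ref{twostate}) holds for this torus with $b=25s$. Its expectations thus tend to $\av A_N$, uniformly in $N$, as do those on $\bbT_{5s,5s}$.

With cutoff (I) these two tori are related exactly by the rotation $\mathsf r$ that takes $(5,0)$ to $(3,4)$. The limit $N\to\infty$ is the same for both cutoffs. Hence $\av\cdot$ is invariant under $\mathsf r$.

Finally, by (\ref{product}),
\[
\om'(A)\,\om'(A')=\lim\av{\tau_xA'\cdot A}-\av A\av{A'} ,
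\]
both along $x=(10k,0)$ and along $\mathsf rx=(6k,8k)$. So the left side is invariant under translations and under $\mathsf r$. Each of these motions therefore multiplies $\om'$ by $\pm1$, and its square preserves $\om'$. Every translation is a square. The angle of $\mathsf r$ is an irrational multiple of $\pi$, so the powers of $\mathsf r^2$ are dense in the rotations. By continuity $\om'$ and $\av\cdot$ are Euclidean invariant. This completes the proof of theorem \ref{thm2}.

\appendix

\section{The free partition function}

Consider one chiral Majorana field on $\bbT_{a,b}$, antiperiodic in at least one direction. Let $P$ be its set of momenta, and define
\be\label{heat}
\log z_P=-\frac14\int_0^\infty\Big(\sum_{p\in P}e^{-tp^2}-\frac{ab}{4\pi t}\Big)\frac{dt}t .
\ee
This treats the two directions symmetrically. Apply Poisson summation in $p_0$, and use
\[
\int_0^\infty\frac a{\sqrt{4\pi t}}\,e^{-tk^2-q^2a^2/4t}\,\frac{dt}t=\frac{e^{-|q|a|k|}}{|q|},\qquad q\ne0 .
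\]
The result is
\be
z_P=e^{-aE_b}\prod_k\big(1\pm e^{-a|k|}\big)^{1/2}.
\ee
The product is over the spatial momenta, and the upper sign is for fields antiperiodic in time. The factor $e^{-aE_b}$ comes from $q=0$. The number $E_b$ is a constant times $1/b$, and the constant depends only on the spatial boundary condition.

We take the ground state energy of the Hamiltonian to be the sum of the $E_b$ over the $2\nu$ chiral fields. The product of the $z_P$ is then the trace of $e^{-aH_b}$, with $R$ inserted if $\psi_-$ is periodic in time. If $\psi_-$ is periodic in space, its $\nu$ zero modes act on a space of dimension $2^{\nu/2}$, which matches the factor $k=0$. This gives the normalizations used in section \ref{transfer}, and the bound (\ref{zbound}).

Now let all fields be antiperiodic, and let $s$ be small with $|\arg s|<\pi/8$. Then
\[
\int e^{sM}d\mu_{G_0}=\prod_{p\in P}\big(1+s^2e^{-2p^2}/p^2\big)^{\nu/2}.
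\]
Split the integral (\ref{heat}) at $t=1$. By Poisson summation the part $t<1$ is $\cO(ab\,e^{-\ell^2/8})$. The part $t>1$ combines with the product to give the summand
\[
\log\big(1+s^2e^{-2p^2}/p^2\big)-\int_1^\infty e^{-tp^2}\,\frac{dt}t .
\]
The two logarithmic singularities at $p=0$ cancel. So the summand is analytic and rapidly decreasing in a strip depending on $s$, and its Riemann sums converge exponentially. Hence, locally uniformly in $s$,
\be\label{massive}
\frac1{\nu ab}\log\Big[z\int e^{sM}d\mu_{G_0}\Big]=\frac12\int\log\Big(1+\frac{s^2e^{-2p^2}}{p^2}\Big)\frac{d^2p}{(2\pi)^2}+\cO_s(e^{-c_s\ell}).
\ee
The first term on the right equals $\frac{s^2}{4\pi}\big(\log\frac1s+\textrm{const}\big)+\cO(s^3)$, with a real absolute constant.

\end{document}
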